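\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\db}{\overline\partial}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}

\begin{document}

\title[The corona theorem on Riemann surfaces]{The corona theorem on Riemann surfaces:\\
number of functions, bounds, and quasiconformal maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $d\ge2$ we construct a Riemann surface on which the corona theorem holds, with bounds, for $d-1$ functions, but fails for $d$ functions. This surface is mapped by an almost conformal diffeomorphism onto one where the corona theorem holds for any number of functions. We also construct a surface on which the corona theorem is true but admits no bounds. In all the examples the bounded holomorphic functions separate points.
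\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

\begin{itemize}
\item[$\D$] the open unit disc;
\item[$H^\infty(R)$] the bounded holomorphic functions on $R$;
\item[$|\cdot|$, $\|\cdot\|$] the Euclidean norm in $\C^m$, and the supremum of $|f|$ for a scalar or vector function $f$;
\item[$g\cdot f$] the bilinear product $\sum_j g_jf_j$;
\item[$\chi$] a fixed smooth function $\C\to[0,1]$, equal to $1$ for $|z|\le1/2$ and to $0$ for $|z|\ge3/4$.
\end{itemize}

\section{Introduction}

This paper compares several forms of the corona theorem on an open Riemann surface $R$.

\begin{df}
The \emph{corona theorem holds for $m$ functions} on $R$ if for every $F\in H^\infty(R)^m$ with $\inf_R|F|>0$ the Bezout equation
\begin{equation}\label{bez}
G\cdot F=1
\end{equation}
has a solution $G\in H^\infty(R)^m$. Let $C(R,m,\delta)\in[0,\infty]$ be the infimum of the numbers $C$ such that \eqref{bez} has a solution with $\|G\|\le C$ whenever $\delta\le|F|\le1$. The theorem holds \emph{with bounds} for $m$ functions if $C(R,m,\delta)<\infty$ for all $\delta>0$.
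\end{df}

The corona theorem holds for all $m$ exactly when $R$ is dense in the maximal ideal space of $H^\infty(R)$. Carleson \cite{Car} proved it, with bounds, for the disc. It is also true for finite bordered surfaces \cite{All,Sto}, where it holds with bounds \cite{Hara}, and for many surfaces of infinite type \cite{Beh,Hara,HN,JM,GJ}. The first counterexample is due to Cole \cite[Chapter 4]{Gam}, and it uses two functions. Further counterexamples were given in \cite{Nak,BD,Lar,Oh}. Recently Pan, Wang and Yu \cite{PWY} disproved the corona theorem in the ball and the polydisc, again with two functions.

These results leave three basic questions. Does the corona theorem for two functions, or for some other fixed number of functions, imply the full corona theorem? Is the corona theorem preserved by quasiconformal maps? Does the corona theorem imply the corona theorem with bounds? To our knowledge none of them has been answered for Riemann surfaces. We answer all three in the negative.

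\begin{theorem}\label{A}
For every $d\ge2$ there is a Riemann surface $R$, whose points are separated by $H^\infty(R)$, such that the corona theorem on $R$ holds with bounds for $m$ functions if $m<d$, and fails for $d$ functions.
\end{theorem}

\begin{theorem}\label{B}
Given $K>1$, the surface $R$ in Theorem \ref{A} can be chosen so that there is a $K$-quasiconformal diffeomorphism of $R$ onto a surface $R'$ on which the corona theorem holds with bounds for all $m$. The dilatation of this map tends to $1$ at infinity, and $H^\infty(R')$ separates points.
\end{theorem}

\begin{theorem}\label{C}
There is a Riemann surface $R$, whose points are separated by $H^\infty(R)$, such that the corona theorem on $R$ holds for all $m$, but $C(R,2,\delta)=\infty$ for some $\delta>0$.
\end{theorem}

In the terminology of Nikolski \cite{Nik}, Theorem \ref{C} gives an algebra $H^\infty(R)$ with no corona whose spectrum is nevertheless invisible. Our surfaces have infinite genus, and we make no claim about plane domains.

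The idea is to make $H^\infty(R)$ behave like an algebra of \emph{smooth} holomorphic functions of several variables. We glue discs together at finitely many points each. A disc attached at two nearby points forces a Lipschitz inequality between the values at these points. A disc attached at $0,h,ih$ forces a discrete Cauchy--Riemann equation. With enough discs, the values of a bounded function at the gluing points converge to a Lipschitz holomorphic function on a prescribed set in $\C^d$, for instance a spherical shell. By Hartogs' theorem the hole of the shell then belongs to the spectrum, but fewer than $d$ functions cannot detect it.

Some ingredients are familiar. Surfaces are assembled from simpler pieces by thin connections in \cite{Gam,Nak,Hara}. We repeatedly solve a Bezout equation approximately and then divide by $G\cdot F$, a standard step that is used for algebras of smooth analytic functions in \cite[Section 3]{ST}. Lemma \ref{c0} is a version of the theorem of Bogdanowicz \cite{Bog} and Pe{\l}czy\'nski \cite{Pel} on polynomials on $c_0$.

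\medskip
\noindent{\bf Plan of the paper.}
In Section \ref{s2} we pass from discs glued at points to a smooth surface. In Section \ref{s3} we reduce the corona problem on this surface to a problem at the gluing points. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}.

\section{Bounded functions on a nodal curve and on its smoothing}\label{s2}

\subsection{Nodal curves}
A \emph{finite surface} is a relatively compact domain with real analytic boundary in an open Riemann surface.

\begin{df}
A \emph{nodal curve} $X$ consists of countably many finite surfaces $X_i$ (the components), a finite set of \emph{marked points} on each $X_i$, and a partition of all marked points into finite sets, called \emph{nodes}. As a topological space, $X$ is the disjoint union $\widetilde X$ of the $X_i$ with each node collapsed to a point.

We write $P$ for the set of nodes, and $A(X)$ for the algebra of bounded holomorphic functions on $\widetilde X$ that are constant on each node. The \emph{trace algebra} is $B(X)=A(X)|_P$. For $u\in B(X)^m$ we put
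\[
\|u\|_B=\inf\{\|f\|: f\in A(X)^m,\ f|_P=u\}.
\]
\end{df}

At each marked point $a$ we fix a local coordinate $z_a\colon\Delta_a\to\D$ with $z_a(a)=0$. The coordinates extend to neighborhoods of the closed discs $\overline\Delta_a$, which are compact and pairwise disjoint.

\subsection{Opening a node}
Let $p=\{a_1,\dots,a_k\}$ be a node, write $z_j=z_{a_j}$, and let $0<t<1/2$. The \emph{neck} is the domain
\[
N_p=\{\zeta\in\widehat\C: |\zeta-3j|>t,\ j=1,\dots,k\}.
\]
To \emph{open} $p$ with parameter $t$, remove the discs $\{|z_j|\le t\}$ and glue in $N_p$, identifying the annuli $\{t<|z_j|<1\}$ and $\{t<|\zeta-3j|<1\}$ by
\begin{equation}\label{glue}
z_j=\frac{t}{\zeta-3j}.
\end{equation}
Formula \eqref{glue} extends each $z_j$ holomorphically to $N_p$. At every point of $N_p$ at most one of the numbers $|z_j|$ exceeds $t$. The set where none of them does is the \emph{core} of the neck. We denote the point $\infty\in N_p$ again by $p$. All the $z_j$ vanish there.

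Opening every node $p$, with parameters $t_p$, gives a complex manifold $R\supset P$ of dimension one. It is connected if $X$ is. Let $\pi\colon R\to X$ be the (discontinuous) map that sends the core of $N_p$ to $p$ and is the identity elsewhere. The maximum principle gives $\|f\circ\pi\|=\|f\|$ for $f\in A(X)^m$.

\subsection{Comparison of the two algebras}

\begin{lemma}\label{open}
Let $X$ be a nodal curve and $0<\e<1$. There are numbers $\tau_p>0$ such that, if $0<t_p\le\tau_p$ for all $p$, then there are linear maps
\[
\Phi\colon A(X)\to H^\infty(R),\qquad \Psi\colon H^\infty(R)\to A(X),
\]
which preserve the values on $P$ and satisfy
\begin{equation}\label{close}
\|\Phi f-f\circ\pi\|\le\e\|f\|,\qquad \|F-(\Psi F)\circ\pi\|\le\e\|F\|.
\end{equation}
These estimates also hold for $\C^m$-valued functions, and for such functions
\begin{equation}\label{inf}
\inf_X|f|\ge\inf_R|f\circ\pi|-\e\|f\|.
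\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the union of the annuli $\{1/2\le|z_a|\le3/4\}$. It is a subset of both $\widetilde X$ and $R$. We measure $(0,1)$-forms supported in $\mathcal T$ by their coefficients in the coordinates $z_a$.

There is a linear operator $S$ on smooth forms $\omega$ supported in $\mathcal T$, and there are constants $K_i\ge1$, such that
\[
\db S\omega=\omega,\qquad S\omega=0\text{ at the marked points},\qquad
\sup_{X_i}|S\omega|\le K_i\sup_{X_i}|\omega|.
\]
Indeed, integrate $\omega$ against a Cauchy kernel of an open surface containing $\overline X_i$ (such a kernel exists by \cite{BS}), and subtract a holomorphic function interpolating the values at the finitely many marked points.

Put $c=\max(1,\|\db\chi\|)$, and let $k_p$ be the number of points in the node $p$. Choose $\tau_p$ so that
\begin{equation}\label{tau}
16\,c\,k_p\tau_pK_i\le\e\quad\text{whenever $p$ meets $X_i$}.
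\end{equation}

\emph{The map $\Phi$.} Let $\mathcal U$ be the Banach space of bounded continuous functions on $\widetilde X$ that are holomorphic off $\mathcal T$ and constant on each node. For $u\in\mathcal U$ and $p=\{a_1,\dots,a_k\}$, let $u_j(z)$ be the function $u-u(p)$ written in the coordinate $z_j$. By the Schwarz lemma, $|u_j(z)|\le4|z|\,\|u\|$ for $|z|\le1/2$. Define a function $Ju$ on $R$ by $Ju=u$ outside the necks, and on $N_p$ by
\[
Ju=\begin{cases}
u(p)+\sum_l u_l(z_l)&\text{on the core},\\[2pt]
u(p)+u_j(z_j)+\chi(z_j)\sum_{l\ne j}u_l(z_l)&\text{where }|z_j|>t_p.
\end{cases}
\]
The first formula remains valid wherever all $|z_j|<1/2$. So $Ju$ is continuous, it is holomorphic off $\mathcal T$, and $Ju(p)=u(p)$. In the sense of distributions,
\[
\db Ju=\db u+\omega(u),\qquad
\omega(u)=\Big(\sum_{l\ne j}u_l(z_l)\Big)\db\chi(z_j)\quad\text{on }\mathcal T\cap\Delta_{a_j}.
\]
By \eqref{tau} we have $\|Ju-u\circ\pi\|\le\frac\e4\|u\|$, and the operator $u\mapsto S\omega(u)$ on $\mathcal U$ has norm at most $\e/4$.

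Hence for $f\in A(X)$ the equation $u+S\omega(u)=f$ has a unique solution $u\in\mathcal U$. It satisfies $u=f$ on $P$, $\|u\|\le\frac43\|f\|$ and $\|u-f\|\le\frac\e3\|f\|$. Since $\db u+\omega(u)=0$, the function $\Phi f:=Ju$ is holomorphic, and the first estimate in \eqref{close} follows.

\emph{The map $\Psi$.} Let $F\in H^\infty(R)$. By Cauchy's formula,
\[
F=F(p)+\sum_lF_l(z_l)\quad\text{on }N_p,
\]
where each $F_l$ is holomorphic in $\D$ and $F_l(0)=0$. The Taylor coefficients of $F_l$ are the Laurent coefficients of positive index of $F$ in $\{t_p<|z_l|<1\}$. Therefore $|F_l(z)|\le2|z|\,\|F\|$ for $|z|\le1/2$.

Define $v$ on $\widetilde X$ by $v=F$ outside the discs $\Delta_a$, and by
\[
v=F-\chi(z_j)\sum_{l\ne j}F_l(z_l)\quad\text{on }\{t_p<|z_j|<1\}.
\]
For $|z_j|\le1/2$ this equals $F(p)+F_j(z_j)$, and we use that formula on the whole disc $|z_j|\le1/2$. Then $v(a_j)=F(p)$, and $\db v$ is supported in $\mathcal T$. By \eqref{tau}, both $\|F-v\circ\pi\|$ and $\|S\db v\|$ are at most $\frac\e8\|F\|$. So $\Psi F:=v-S\db v$ has the required properties.

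The vector-valued estimates follow by applying the scalar ones to $\xi\cdot f$ and $\xi\cdot F$ for unit vectors $\xi$. Finally, on the removed discs $|f-f(p)|\le2t_p\|f\|\le\e\|f\|$, which gives \eqref{inf}.
\end{proof}

\section{Reduction of the corona problem to the trace algebra}\label{s3}

\begin{theorem}\label{red}
Let $X$ be a connected nodal curve with nodes $p_1,p_2,\dots$, all of whose components are copies of $\D$, and let $0<\e<1$. Open $p_n$ with a parameter $t_n$ that is small enough in terms of $X,\e,t_1,\dots,t_{n-1}$. Then the resulting Riemann surface $R$ has the following properties.
\begin{enumerate}
\item The conclusions of Lemma \ref{open} hold. In particular $H^\infty(R)|_P=B(X)$ and $\|F|_P\|_B\le2\|F\|$.
\item $H^\infty(R)$ separates the points of $R$.
\item Let $F\in H^\infty(R)^m$ with $0<\delta\le|F|\le1$. Suppose that $v\cdot F=1$ on $P$ for some $v\in B(X)^m$ with $\|v\|_B<M$. Then \eqref{bez} has a solution whose norm is bounded in terms of $R,m,\delta,M$ only.
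\end{enumerate}
\end{theorem}

\subsection{Choice of the parameters}
Let $X^n$ be the nodal curve obtained from $X$ by opening $p_1,\dots,p_n$. All but finitely many of its components are discs. We use the corona theorem with bounds for finite surfaces: $C(W,m,\delta)<\infty$ for every finite surface $W$ and all $m,\delta$ \cite{Car,Hara}. It gives a number $\Gamma_n\ge1$ with the following property. On any component of $X^n$, if $m\le n$ and $f$ is a holomorphic $m$-tuple with $1/n\le|f|\le2$, then $\gamma\cdot f=1$ for some holomorphic $\gamma$ with $\|\gamma\|\le\Gamma_n$.

Let $Y_n\subset X^n$ be the union of the closed necks of $p_1,\dots,p_n$ and the sets
\[
\{z\in X_i:|z|\le1-1/n\}\setminus\bigcup_a\Delta_a,\qquad i\le n.
\]
This compact set contains no marked point of $X^n$, and it is not affected by opening later nodes. Fix a metric $d_n$ on it.

Given two distinct unmarked points of $X^n$, finite interpolation gives a function in $A(X^n)$ that equals $1$ at the first point and vanishes at the second and at all nodes. By compactness there is $\eta_n>0$ such that, whenever $l\le n$, $x,y\in Y_l$ and $d_l(x,y)\ge1/n$, some $f\in A(X^n)$ with $\|f\|\le1$ has $|f(x)-f(y)|\ge\eta_n$. Put
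\[
\e_0=\e,\qquad \e_n=\min\Big(\frac{\eta_n}3,\ \frac1{100\,n\Gamma_n}\Big)\quad(n\ge1).
\]

Lemma \ref{open}, applied to $X^n$ and $\e_n$, gives thresholds $\tau^n_j$ for the nodes $p_j$, $j>n$. They depend only on $X,\e,t_1,\dots,t_n$. We require
\[
t_j\le\min_{0\le n<j}\tau^n_j .
\]
The surface $R$ is obtained from each $X^n$ by opening its nodes. So for every $n\ge0$ we get maps $\pi_n$, $\Phi_n$, $\Psi_n$ relating $R$ to $X^n$, with error $\e_n$.

\subsection{Proof of Theorem \ref{red}}
Statement (1) is the case $n=0$. Two distinct points $x,y\in R$ lie in some $Y_l$, and $d_l(x,y)\ge1/n$ for large $n$. Since $2\e_n<\eta_n$, they are separated by a function $\Phi_nf$. This proves (2).

For (3), statement (1) gives $H\in H^\infty(R)^m$ with $H|_P=v$ and $\|H\|\le2M$. Fix an integer $n\ge\max(m,M,2/\delta)$, and put $f=\Psi_nF$, $h=\Psi_nH$. Then $\|f\|\le2$ and $\|h\|\le4n$. By \eqref{close} and \eqref{inf},
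\[
|f|\ge\delta-3\e_n\ge1/n\quad\text{on }X^n.
\]
Solve $\gamma\cdot f=1$ on each component separately, with $\|\gamma\|\le\Gamma_n$. The function $1-h\cdot f$ vanishes at every node of $X^n$, because $\Psi_n$ preserves the values there. Therefore
\[
g=h+(1-h\cdot f)\gamma
\]
belongs to $A(X^n)^m$. It satisfies $g\cdot f=1$ and $\|g\|\le13n\Gamma_n$. For $G_0=\Phi_ng$ we obtain
\[
|G_0\cdot F-1|\le|G_0-g\circ\pi_n|\,|F|+\|g\|\,|F-f\circ\pi_n|\le2\e_n\|g\|<\tfrac12.
\]
Thus $G=G_0/(G_0\cdot F)$ solves \eqref{bez}, and $\|G\|\le52n\Gamma_n$. \qed

\subsection{From approximate to exact solutions in the trace algebra}

\begin{lemma}\label{inv}
Suppose that every component of $X$ is a disc with at most three marked points. Let $u,v\in B(X)^m$ and $|u|\ge\delta>0$ on $P$. Suppose that $|v\cdot u-1|\le1/2$ outside a finite set $P_0\subset P$. Then there is $v'\in B(X)^m$ with $v'\cdot u=1$, whose norm is bounded in terms of $X$, $P_0$, $\delta$ and upper bounds for $\|u\|_B$, $\|v\|_B$.
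\end{lemma}

\begin{proof}
A node meets only finitely many discs, so its indicator function lies in $B(X)$ by Lagrange interpolation. Hence we may replace $v$ by $\overline u/|u|^2$ on $P_0$, with a controlled change of norm. Now $w=v\cdot u$ satisfies $|w|\ge1/2$ on all of $P$.

Take $f\in A(X)$ with $f|_P=w$ and $\|f\|\le2\|w\|_B$. On a disc with set of marked points $Z$, put
\[
g=\frac1f\Big(1-\prod_{a\in Z}\Big(1-\frac f{f(a)}\Big)\Big).
\]
This is a polynomial in $f$, and $|g|\le6+12\|f\|+8\|f\|^2$. Also $g(a)=1/f(a)$ for $a\in Z$. So $g\in A(X)$ and $g|_P=1/w$. Take $v'=v/w$.
\end{proof}

\section{The number of functions}\label{s4}

\subsection{A curve whose traces are smooth holomorphic functions}\label{s41}
Let $E$ be a complex normed space with a finite or countable algebraic basis of unit vectors $e_1,e_2,\dots$, and let $E_l$ be the span of the $e_j$ with $j\le l$. Let $Q$ be one of the following sets:
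\[
\text{the shell }\{2\le|y|\le3\}\subset E=\C^d\quad(d\ge2),\qquad\text{or the closed unit ball of }E.
\]
Fix $0<\rho\le1$ and an integer $k_0$ with $2^{-k_0}\le\rho/4$. For $k\ge k_0$, let $L_k$ be the finite set of points of $Q\cap E_k$ whose coordinates lie in $2^{-k}(\Z+i\Z)$. These sets increase, and their union $L$ is dense in $Q$.

The nodes of the curve $X(Q)$ are the pairs $(y,k)$ with $y\in L_k$. We call $k$ the \emph{level} of the node. The components are discs of two kinds, and each comes with an affine map $\phi\colon\D\to E$. Write $h=2^{-k}$.

\begin{itemize}
\item[(I)] For $y\in L_k$ and $y'\in L_{k+1}$ with $\|y-y'\|\le\rho/4$, take one disc with marked points $0$ and $b=(\|y-y'\|+h)/\rho$. They belong to the nodes $(y,k)$ and $(y',k+1)$. Put $\phi(\zeta)=y+\zeta(y'-y)/b$.
\item[(II)] Whenever $y$, $y+he_j$ and $y+ihe_j$ lie in $L_k$, take two discs with marked points $0$, $h/\rho$, $ih/\rho$. These belong to the nodes of level $k$ over the three points, in this order. Put $\phi(\zeta)=y+\rho\zeta e_j$.
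\end{itemize}

The second disc in (II) will only be needed in Section \ref{s5}. Each node meets finitely many discs. The curve is connected, because $Q$ is connected and $L$ is dense in it.

The maps $\phi$ take values within distance $\rho$ of $Q$, and they send every marked point of the node $(y,k)$ to $y$. Consequently, if $V$ is a polynomial in finitely many coordinates, then $V\circ\phi\in A(X(Q))$, and its trace is $(y,k)\mapsto V(y)$. The next lemma goes in the opposite direction.

\begin{lemma}\label{limit}
For every $u\in B(X(Q))^m$ there is a map $U\colon Q\to\C^m$ such that
\begin{equation}\label{lim}
|u(y,k)-U(y)|\le C2^{-k}\|u\|_B,\qquad |U(y)-U(y')|\le C\|u\|_B\|y-y'\|,
\end{equation}
where $C$ depends only on $\rho$. For each $l$, the map $U$ is holomorphic in the interior of $Q\cap E_l$ relative to $E_l$.
\end{lemma}

\begin{proof}
If $f\in H^\infty(\D)^m$ and $|\zeta|\le1/2$, then
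\begin{equation}\label{taylor}
|f(\zeta)-f(0)|\le2|\zeta|\,\|f\|,\qquad |f(\zeta)-f(0)-f'(0)\zeta|\le2|\zeta|^2\|f\|.
\end{equation}
On the discs (I), the first inequality gives
\[
|u(y,k)-u(y',k+1)|\le2\rho^{-1}(\|y-y'\|+2^{-k})\|u\|_B .
\]
Taking $y'=y$, we see that $U(y)=\lim_ku(y,k)$ exists on $L$ and satisfies the first estimate in \eqref{lim}. Letting $k\to\infty$ gives the second estimate for $\|y-y'\|\le\rho/4$. For larger distances it is trivial. So $U$ extends to $Q$ by continuity.

For a disc (II), put
\[
\alpha=u(y+he_j,k)-u(y,k),\qquad\beta=u(y+ihe_j,k)-u(y,k).
\]
The second inequality in \eqref{taylor} gives
\begin{equation}\label{CR}
|\alpha+i\beta|\le4\rho^{-2}h^2\|u\|_B.
\end{equation}
We may assume $l\le\dim E$. Let $j\le l$, and let $\theta$ be a smooth function with compact support in the interior of $Q\cap E_l$. Multiply $\alpha+i\beta$ by $\theta(y)h^{2l-1}$ and sum over $y\in L_k\cap E_l$. By \eqref{CR} the sum is $O(h)$. By summation by parts and \eqref{lim}, it tends to $-2\int_{E_l}U\,\partial\theta/\partial\overline y_j$ as $k\to\infty$. Hence $\partial U/\partial\overline y_j=0$.
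\end{proof}

\subsection{Proof of Theorem \ref{A}}\label{s42}
Let $Q$ be the shell in $\C^d$, let $\rho=1$, and put $X=X(Q)$. Let $R$ be given by Theorem \ref{red} with $\e=1/8$. Then $H^\infty(R)$ separates points.

\emph{Failure for $d$ functions.} The maps $\phi$ form an element $\phi\in A(X)^d$ with $1\le|\phi|\le4$. We claim that
\begin{equation}\label{nosol}
\text{there is no }v\in B(X)^d\text{ with }v\cdot\phi=1\text{ on }P.
\end{equation}
Otherwise Lemma \ref{limit} gives a holomorphic map $V$ on $\{2<|y|<3\}$ with $V(y)\cdot y=1$. By Hartogs' theorem $V$ extends to the ball $|y|<3$, and the identity persists. This is absurd at $y=0$.

Now $F=\Phi\phi$ satisfies $|F|\ge1/2$ on $R$ and $F=\phi$ on $P$. A solution of \eqref{bez}, restricted to $P$, would contradict \eqref{nosol}.

\emph{Bounds for $m<d$ functions.} Fix $\delta>0$. Let $\mathcal K$ be the set of maps $U\colon Q\to\C^m$ that are holomorphic in the interior, satisfy $\delta\le|U|\le1$, and have Lipschitz constant at most $2C$, with $C$ from \eqref{lim}. This set is compact in the uniform norm.

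Each $U\in\mathcal K$ extends holomorphically to the ball $|y|<3$. The zero set of the extension is a compact analytic set, so it is finite. On the other hand, its dimension at each of its points is at least $d-m\ge1$. So it is empty.

The maximal ideal space of the ball algebra is the closed ball, and polynomials are dense in that algebra. Hence there is a polynomial map $V$ with
\begin{equation}\label{quarter}
\sup_Q|V\cdot U-1|<1/4.
\end{equation}
This is an open condition on $U$. So a fixed finite list of polynomial maps $V$ serves all $U\in\mathcal K$.

Let $F\in H^\infty(R)^m$ with $\delta\le|F|\le1$, and put $u=F|_P$. Then $\|u\|_B\le2$, and the map $U$ of Lemma \ref{limit} lies in $\mathcal K$. Choose $V$ from the list, and put $v(y,k)=V(y)$. The norm $\|v\|_B$ is bounded independently of $F$. By \eqref{lim} and \eqref{quarter}, $|v\cdot u-1|\le1/2$ at all nodes of level at least $k_1$, where $k_1$ does not depend on $F$. Only finitely many nodes have a lower level. Lemma \ref{inv} and Theorem \ref{red}(3) now give a solution of \eqref{bez} whose norm is bounded independently of $F$. \qed

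\begin{rem}
The Lipschitz estimate is essential here. For merely bounded holomorphic functions on the shell, the corona theorem fails already for two functions, by \cite{PWY} and Hartogs' theorem.
\end{rem}

\section{Quasiconformal deformation}\label{s5}

In this section we prove Theorem \ref{B}. Let $X$ be the curve of Section \ref{s42}.

\subsection{The deformed surface}
Fix a small $\kappa\in(0,1)$, and put $\kappa_k=\kappa2^{-k/2}$. In the second disc of each pair (II) of level $k$, move the marked point $ih$ to $i(1+\kappa_k)h$. Keep everything else unchanged, and call the new curve $X'$. On the discs (II) of both curves, use the coordinates $z_a=4(\zeta-a)/h$. On the discs (I), use the same coordinates for both curves.

On each modified disc put
\[
\psi(\zeta)=\zeta+i\kappa_kh\,\chi\big(2(\zeta-ih)/h\big),
\]
and let $\psi$ be the identity on the other discs. The derivative of $\psi$ differs from the identity by $O(\kappa_k)$. So for small $\kappa$ it is a diffeomorphism of $\D$ with dilatation $1+O(\kappa_k)$. It is a translation on $|\zeta-ih|\le h/4$ and the identity on $|\zeta-ih|\ge3h/8$. In particular it respects the coordinates $z_a$.

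Choose the parameters $t_n$ successively so that Theorem \ref{red} applies to both $X$ and $X'$. Call the two surfaces $R$ and $R'$. Extended by the identity on the necks, $\psi$ becomes a diffeomorphism $R\to R'$. It is $K$-quasiconformal if $\kappa$ is small. Each level contains finitely many discs, and $\psi$ is conformal outside a compact subset of each. Hence the dilatation tends to $1$ at infinity.

\subsection{The corona theorem on $R'$}
Let $u\in B(X')^m$. The proof of Lemma \ref{limit} uses only the discs (I) and the first disc of each pair (II). So it still gives a holomorphic map $U$ satisfying \eqref{lim}.

With $\alpha,\beta$ as in that proof, \eqref{taylor} on the two discs of a pair gives
\[
\beta=i\alpha+O(h^2)\|u\|_B,\qquad\beta=i(1+\kappa_k)\alpha+O(h^2)\|u\|_B.
\]
Therefore $|\alpha|=O(h^{3/2})\|u\|_B/\kappa$. The same summation by parts, applied to $\alpha$, shows that $\partial U/\partial(\operatorname{Re}y_j)=0$ for every $j$. Since $U$ is holomorphic and the open shell is connected, $U$ is constant.

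Now let $m$ be arbitrary, let $F\in H^\infty(R')^m$ with $\delta\le|F|\le1$, and put $u=F|_P$. The constant vector $v=\overline U/|U|^2$ has norm at most $1/\delta$. By \eqref{lim}, $|v\cdot u-1|\le1/2$ outside a finite set of nodes that depends only on $\delta$. Lemma \ref{inv} and Theorem \ref{red}(3) give $C(R',m,\delta)<\infty$. \qed

\section{A corona theorem without bounds}\label{s6}

For Theorem \ref{C} we attach a sequence of increasingly bad finite curves to a curve $X(Q)$ of infinite dimension. The latter prevents the bad data from being combined into a single counterexample.

\subsection{Preliminaries for the proof}
Let $Q^*$ be the shell in $\C^2$, and let $X^*$ be the curve of Section \ref{s42} for $d=2$. Denote its maps by $\phi^*$. For $n\ge1$, let $P_n$ be a separate copy of the set of nodes of $X^*$ of the first $n$ levels. Let $\mathcal D_n$ be a separate copy of the finite family of discs of $X^*$ whose marked points all belong to these nodes. For $p\in P_n$, let $x(p)\in Q^*$ be the point under $p$.

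Let $E$ be the space of finitely supported families $y=(y_p)$, $p\in\bigsqcup_nP_n$, with the norm
\[
\|y\|=\max_n\sum_{p\in P_n}|y_p|.
\]
Enumerate its standard basis $(e_p)$, and let $Q$ be its closed unit ball. We call the sets $P_n$ \emph{blocks}, and write $\Pi_n$ for the projection onto the first $n$ blocks. Let $\mathcal P$ be the uniform closure on $Q$ of the polynomials in finitely many coordinates.

\begin{lemma}\label{c0}
Let $U\colon Q\to\C^m$ be Lipschitz, and holomorphic in the interior of each $Q\cap E_l$. Then $U\in\mathcal P^m$. If also $\inf_Q|U|>0$, then there is a polynomial map $V$ in finitely many coordinates with $\sup_Q|V\cdot U-1|<1/4$.
\end{lemma}

\begin{proof}
We first show, by induction on $k$, that every bounded $k$-linear form $T$ on $E$ satisfies
\begin{equation}\label{tail}
\sup\{|T(y^1,\dots,y^k)|:y^j\in Q,\ \Pi_\nu y^k=0\}\to0\quad\text{as }\nu\to\infty.
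\end{equation}
Suppose that $|T(y_\nu^1,\dots,y_\nu^k)|\ge\eta>0$, where $y^j_\nu\in Q$ and $\Pi_\nu y^k_\nu=0$ for all $\nu$. Fix $n$, and for $j<k$ write $y^j_\nu=\Pi_ny^j_\nu+(I-\Pi_n)y^j_\nu$. A term containing some $\Pi_ny^j_\nu$ is a combination, with bounded coefficients, of finitely many $(k-1)$-linear forms with last argument $y_\nu^k$. By induction it tends to $0$. (For $k=1$ there are no such terms.)

So for every $n$ there are $w^1,\dots,w^k\in Q$, all annihilated by $\Pi_n$, with $T(w^1,\dots,w^k)\ge\eta/2$. These vectors have finite support. Hence we can choose $s$ such $k$-tuples $(w_r^j)_j$, $r=1,\dots,s$, supported on disjoint groups of blocks.

Let $\theta_r^j$, $j<k$, be independent and uniformly distributed on the unit circle, and put $\theta_r^k=\prod_{j<k}\overline{\theta_r^j}$. The vectors $\sum_r\theta^j_rw^j_r$ lie in $Q$. The mean value of $T$ on them is $\sum_rT(w_r^1,\dots,w_r^k)\ge s\eta/2$. This is impossible for large $s$, and \eqref{tail} follows.

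Let $U_k$ be the homogeneous Taylor polynomials of $U$ at $0$. They are bounded by $\|U\|$ on $Q$. By polarization and \eqref{tail}, $U_k\circ\Pi_\nu\to U_k$ uniformly on $Q$. So $U(ry)=\sum_kr^kU_k(y)$ belongs to $\mathcal P^m$ for $r<1$. Since $U$ is Lipschitz, $U\in\mathcal P^m$.

Finally, let $\widehat Q$ be the product of the closed unit balls of the blocks. It is compact, $Q$ is dense in it, and $\mathcal P\subset C(\widehat Q)$. The values of a character of $\mathcal P$ on the coordinates form a point of $\widehat Q$, as one sees by applying the character to linear functionals on each block. The character is evaluation at that point. So if $\inf_Q|U|>0$, the components of $U$ generate the unit ideal of $\mathcal P$. Approximating a solution of the Bezout equation by polynomials gives $V$.
\end{proof}

\subsection{The curve and the data}
Fix $o\in Q^*$. There are constants $0<c_0\le1$ and $C_0\ge4$ such that for each $x\in Q^*$ some entire map $\sigma_x\colon\C\to\C^2$ satisfies
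\[
\sigma_x(0)=o,\qquad\sigma_x(1)=x,\qquad c_0\le|\sigma_x(s)|\le C_0\quad(|s|\le2).
\]
Indeed, choose linear coordinates in which $o$ and $x$ both have nonzero first coordinate. Interpolate that coordinate by an exponential and the other one linearly. Adding $s(x'-x)$ handles all $x'$ near $x$, and $Q^*$ is compact.

Choose an integer $M$ with $\frac32C_0(3/4)^{M-1}\le c_0/2$, and then $0<\rho\le1/2$ with $(1+\rho)^M\le2$. Define
\[
W_n(y)=o+\sum_{p\in P_n}\big(\sigma_{x(p)}(y_p^M)-o\big).
\]
Let $\|y\|\le1+\rho$. All coordinates of $y$ in $P_n$, except a largest one, have modulus at most $3/4$. By the Schwarz lemma, their total contribution is at most $\frac32C_0(3/4)^{M-1}\le c_0/2$. Thus
\begin{equation}\label{W}
c_0/2\le|W_n(y)|\le2C_0\qquad(\|y\|\le1+\rho).
\end{equation}
Moreover, $W_n(e_p)=x(p)$ for $p\in P_n$, and $W_n(e_p)=o$ for all other $p$.

Form the curve $X(Q)$ with this $\rho$. For each $p\in\bigsqcup_nP_n$, choose a level $k(p)$ with $e_p\in L_{k(p)}$. Add all the discs of the families $\mathcal D_n$, placing the marked points that belonged to $p$ in the node $(e_p,k(p))$. The resulting nodal curve $X$ is connected, and it has the same set of nodes $P$ as $X(Q)$. Each of its discs has at most three marked points.

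Define $f_n\in A(X)^2$ by
\[
f_n=\begin{cases}
W_n\circ\phi&\text{on the discs of }X(Q),\\
\phi^*&\text{on the discs of }\mathcal D_n,\\
o&\text{on the discs of }\mathcal D_{n'},\ n'\ne n.
\end{cases}
\]
These definitions agree at the nodes, and $c_0/2\le|f_n|\le2C_0$ by \eqref{W}. Let $R$ be given by Theorem \ref{red} with $\e=c_0/(8C_0)$. Then $H^\infty(R)$ separates points.

\subsection{Proof of Theorem \ref{C}}
\emph{The corona theorem holds.} Let $F\in H^\infty(R)^m$ with $0<\delta\le|F|\le1$, and put $u=F|_P$. Lemma \ref{limit} applies to $u$, since $X$ contains $X(Q)$. It gives a map $U$ with $|U|\ge\delta$ on $Q$. Let $V$ be as in Lemma \ref{c0}, and put $v(y,k)=V(y)$.

Then $v\in B(X)^m$. On the discs of $X(Q)$ it is interpolated by $V\circ\phi$. On the discs of $\mathcal D_n$ it is interpolated by the constant $V(0)$ for all large $n$, because $V$ involves only finitely many coordinates. On the finitely many remaining discs we use Lagrange interpolation.

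By \eqref{lim}, $|v\cdot u-1|\le1/2$ at all but finitely many nodes. Lemma \ref{inv} and Theorem \ref{red}(3) give a solution of \eqref{bez}.

\emph{There are no bounds.} The pairs $F_n=\Phi f_n$ satisfy $c_0/4\le|F_n|\le4C_0$. Put $\delta=c_0/(16C_0)$, and suppose that $C(R,2,\delta)<\infty$. Then there are uniformly bounded $G_n\in H^\infty(R)^2$ with $G_n\cdot F_n=1$. The pairs $g_n=\Psi G_n$ are uniformly bounded, and $g_n\cdot f_n=1$ on $P$.

Restrict $g_n$ to $\mathcal D_n$, and view this family as a part of $X^*$. Every disc of $X^*$ occurs in it for all large $n$. By Montel's theorem and a diagonal argument, a subsequence of these restrictions converges to some $g\in A(X^*)^2$. It satisfies $g\cdot\phi^*=1$ at every node of $X^*$. This contradicts \eqref{nosol}. Hence $C(R,2,\delta)=\infty$. \qed

\end{document}
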